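\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\RR}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Dcal}{\mathcal D}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Ical}{\mathcal I}
\newcommand{\Jcal}{\mathcal J}
\newcommand{\Kcal}{\mathcal K}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Ucal}{\mathcal U}
\newcommand{\fin}{f_{\mathrm{in}}}
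\newcommand{\Flin}{F^{\mathrm{lin}}}
\newcommand{\rosc}{\rho^{\mathrm{osc}}}
\newcommand{\step}[1]{\smallskip\noindent\textit{Step #1)}}
\DeclareMathOperator{\supp}{supp}

\title{Nonlinear Phase Mixing in Vlasov--Poisson System\\ near a Point Mass without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Vlasov--Poisson system for a gas of small mass $\e$ on bound orbits around a point mass, which may be fixed or free to recoil. Nonlinear phase mixing for this system was previously proved in spherical symmetry, up to time $\e^{-1}(\log 1/\e)^{-2}$. We prove it without any symmetry, up to time $T/\e$, for every $T$ before the orbit-averaged dynamics reach a radial orbit. For $k\ge1$, the $k$-th time derivative of the density is $O(t^{-M}+\e^k)$ for every $M$, in every $C^q$ norm. The second term is absent in spherical symmetry, and it cannot be dropped in general. The proof uses the dynamical energy as a coordinate, but no dynamical angle. The top order estimate is closed with the Kepler scaling field and a smoothing estimate for the nonlinear flow.
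\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Vlasov--Poisson system near a point mass}
Consider a collisionless gas around a much heavier body, such as a star cluster around a massive black hole. We write its distribution function as $\e f(t,x,v)$, with $(x,v)\in\RR^3\times\RR^3$ and $\e$ small. Then
\begin{equation}\label{VP}
\begin{gathered}
\rd_tf+v\cdot\nb_xf-\frac{x}{|x|^3}\cdot\nb_vf-\e\nb_x\varphi\cdot\nb_vf=0,\qquad f|_{t=0}=\fin,\\
\rho=\int f\,dv,\qquad \varphi=\Gcal\rho:=\iota\big(\Delta^{-1}\rho-\mu\,x\cdot(\nb\Delta^{-1}\rho)(0)\big).
\end{gathered}
\end{equation}
The constants $\iota=\pm1$ and $\mu\in\RR$ are fixed. The sign $\iota=1$ is gravitational, and $\iota=-1$ describes a plasma around an attracting charge. If $\mu=0$, the central body is an external potential. If $\iota=\mu=1$, it moves under the pull of the gas, and \eqref{VP} is written in the frame attached to it.

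Bound particles do not disperse, so the gas can relax only by phase mixing. Orbits of different energies have different periods; hence the gas spreads along each orbit, and its velocity averages stop oscillating. For $\mu=0$, Chaturvedi--Luk \cite{CL24} proved this for the linear equation without symmetry. They also proved it for the nonlinear system in spherical symmetry, up to time $\e^{-1}(\log1/\e)^{-2}$. Eo \cite{Eo26} obtained the analogous nonlinear theorem for the spherically symmetric Einstein--Vlasov system near Schwarzschild.

Question 1.1 of \cite{CL24} asks for the behavior of small solutions with or without symmetry. As explained there, the nonlinear argument needs symmetry in an essential way: it is carried out in action angle variables of the nonlinear potential, and a general potential has none. In this paper we remove the symmetry assumption, and we reach the full time scale $\e^{-1}$.

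\subsection{Kepler flow and the secular time scale}
Write $z=(x,v)$, $\{g,h\}=\nb_xg\cdot\nb_vh-\nb_vg\cdot\nb_xh$ and $X_hg=\{g,h\}$. Set
\[
H_0=\frac{|v|^2}2-\frac1{|x|},\qquad L=x\times v,\qquad \Ucal=\{H_0<0,\ L\ne0\}.
\]
Thus $\Ucal$ is the union of the nondegenerate Kepler ellipses, circles included. The flow $\Phi^0_t$ of $X_0:=X_{H_0}$ is periodic on $\Ucal$, with frequency $\Omega=(-2H_0)^{3/2}$. The Hamiltonian field $\Theta=\Omega^{-1}X_0$ generates a $2\pi$-periodic flow $\Theta_\theta$, and the orbit average is
\[
\Pi g=\frac1{2\pi}\int_0^{2\pi}g\circ\Theta_\theta\,d\theta .
\]
We call $g$ \emph{invariant} if $\Theta g=0$.

Outside symmetry, the ellipses exert torques on each other and deform at the rate $\e$. The classical model for this motion is the secular system \cite{ST16}
\begin{equation}\label{sec}
\rd_s\bar f+\{\bar f,\Pi\bar\varphi\}=0,\qquad \bar\varphi=\Gcal\bar\rho,\qquad\bar\rho=\int\bar f\,dv,\qquad\bar f|_{s=0}=\Pi\fin,
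\end{equation}
in the slow time $s=\e t$. Let $T_*=T_*(\fin)\in(0,\infty]$ be the lifespan of its smooth solution with compact support in $\Ucal$. By Proposition~\ref{prop:LWP}, $T_*$ is finite only if $|L|$ fails to stay away from zero on the support, that is, only if some ellipses approach a collision with the point mass.

\subsection{Nonlinear phase mixing statement}
Throughout the paper, $\jt=1+|t|$.

\begin{thm}\label{thm:main}
Let $\fin\in C_c^\infty(\Ucal)$ be nonnegative, and let $0<T<T_*$. There is $\e_0>0$ such that, for $0<\e\le\e_0$, the solution of \eqref{VP} exists and is smooth on $[0,T/\e]$. Its support stays in a compact subset of $\Ucal$ which is independent of $\e$, and the following statements hold for $0\le t\le T/\e$.
\begin{enumerate}
\item (Growth of the derivatives of $f$) For every $\alpha$,
\[
\sup_{x,v}|\rd_{x,v}^\alpha f|\le C\jt^{|\alpha|}.
\]
\item (Improved bounds in dynamical variables) Let $F$ be the distribution function in the variables of Definition~\ref{def:w}, and let $\Lambda,Z_i,S$ be the vector fields of Subsection~\ref{ss:vf}. For all $j,\beta,k$,
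\[
\sup|\Lambda^jZ^\beta S^kF|\le C\jt^j .
\]
\item (Decay of the moments and of the potential) For every $c\in C^\infty(\RR^6)$, $k\ge1$, $M\ge0$ and $\alpha$,
\begin{equation}\label{decay}
\Big|\rd_t^k\rd_x^\alpha\int cf\,dv\Big|+|\rd_t^k\rd_x^\alpha\varphi|\le C\big(\jt^{-M}+\e^k\big),
\end{equation}
uniformly for $x$ in bounded sets.
\item (Spherical symmetry) If $\fin$ is spherically symmetric, then $T_*=\infty$, and \eqref{decay} holds without the term $\e^k$.
\end{enumerate}
The constants $C$ are independent of $\e$ and $t$.
\end{thm}

In other words, the motion on the orbital time scale is damped faster than any power of $t$, and what remains varies on the time scale $\e^{-1}$. The remaining motion does occur.

\begin{prop}\label{prop:sharp}
There are a nonnegative $\fin\in C_c^\infty(\Ucal)$, a function $a\in C_c^\infty(\RR^3)$ and $\gamma>0$ such that, for all small $\e$,
\[
\frac d{dt}\int a\rho\,dx\ge\gamma\e\qquad\text{for }\ \e^{-1/2}\le t\le\gamma/\e .
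\]
\end{prop}

For these data $\rho$ changes by an amount of order one long after the orbital oscillations have decayed. So the decay estimate of \cite{CL24} is false without symmetry, and the term $\e$ in \eqref{decay} for $k=1$ is sharp.

\begin{rmk}[The range of $T$]
In spherical symmetry, $|L|$ is conserved by \eqref{sec}. If $\fin$ is symmetric about the $x_3$-axis, then $L_3$ is conserved; hence $T_*=\infty$ also for axisymmetric data with $L_3\ne0$ on the support, such as rotating tori. In both cases $T$ is arbitrary. In particular, part (4) removes the logarithmic loss from the time scale of \cite{CL24}. It also allows circular orbits, which are excluded there.
\end{rmk}

\begin{rmk}[What is not proved]
The theorem is not global in time. The scale $\e^{-1}$ is the one at which nonlinear echoes set in \cite{Bed21}. Each constant above involves finitely many derivatives of $\fin$, but we do not optimize their number, whereas \cite{CL24} obtains the rate $\jt^{-N}$ from $N+1$ derivatives. Finally, the proof uses that all unperturbed orbits are closed, so it does not treat general central potentials.
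\end{rmk}

\subsection{Ideas of proof}
\subsubsection{Dynamical energy and the period function}
We take from \cite{Eo26}, and from \cite{CL24} before it, the following mechanism. One uses the dynamical energy as a coordinate, so that the only growing derivative of $f$ is multiplied in the equation by the decaying factor $\rd_t\varphi$. Derivatives along which the period is constant are then bounded. If the period is strictly monotone along a direction in the velocity fiber, the growing derivative can be traded for that direction, which is integrated by parts in every moment. Ellipticity then gains two derivatives for the potential.

We observe that this mechanism does not need an angle variable. We make the energy a coordinate by rescaling the length of the velocity at fixed $x$. The fiber direction is the speed, in place of the angular momentum used in \cite{Eo26,CL24}, and the monotonicity is Kepler's third law. The role of the vector field $Z$ of \cite{Eo26} is played by all fields tangent to the energy surfaces which commute with the Kepler flow.

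\subsubsection{The scaling vector field}
In \cite{Eo26,CL24} one also commutes with a field $Y_H$, the analogue of $t\rd_x+\rd_v$. It costs a factor of $t$ each time it falls on the potential. We use instead the generator of the Kepler scaling,
\[
S=\jt\rd_t+\tfrac23x\cdot\nb_x-\tfrac13v\cdot\nb_v .
\]
On the potential, $S$ produces only $\jt\rd_t$ and spatial derivatives. We therefore propagate bounds for $(\jt\rd_t)^k\rd_x^\alpha\varphi$, which are compatible with both the initial decay and the slow drift.

\subsubsection{Top order estimate}
The elliptic gain controls all top order terms but one, the pure time derivative $\psi=(\jt\rd_t)^N\varphi$. This term carries the echoes. It satisfies a Volterra equation whose kernel grows like $\e(t-\tau)$. Both factors in the growing part of the kernel are derivatives along the Kepler flow. Such derivatives satisfy a smoothing estimate of Kato type \cite{Ka66}, which gains $t^{1/2}$ in $L^2_t$ on each factor. The resulting inequality closes by Gronwall's lemma on $[0,T/\e]$, with no logarithmic loss. To prove the smoothing estimate for the nonlinear flow, we compare it with the Kepler flow starting from the final time, in the spirit of the future-defined coordinates of \cite{CL24,Eo26}.

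\subsubsection{Closing the bootstrap}
Since $T$ is not small, the nonlinear terms are not small either. We recover the bootstrap constant, and the control of the support, by averaging over the orbits and comparing with \eqref{sec}. The decay to all orders then follows by an induction.

\subsection{Related works}
\subsubsection{Phase mixing for trapped particles}
Linear phase mixing in a central potential was proved by Rioseco--Sarbach \cite{RS20}. Had\v zi\'c--Schrecker \cite{HS25} proved quantitative linear damping around steady states with a point mass, for radial perturbations. Besides \cite{CL24,Eo26}, the closest nonlinear result is that of Faou--Rousset--Seetohul \cite{FRS26}, who control perturbations of inhomogeneous states of the one-dimensional HMF model up to time $1/(C\e)$. In these three nonlinear works, the characteristics in a frozen potential are integrable.

\subsubsection{Landau damping and dispersion}
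On the torus, nonlinear Landau damping holds for all time for analytic and Gevrey data \cite{MV11,BMM16}. Estimating the field separately through a Volterra equation comes from those works; see \cite{Smu16} for commuting vector fields in the Vlasov--Poisson system. For unbound particles near a point charge or mass, the decay is dispersive \cite{PWY22,KW25}.

\subsubsection{Averaging}
Orbit averaging goes back to Gauss, and \eqref{sec} was derived by the method of multiple scales in \cite{ST16}. Averaging of transport equations along a fast periodic flow is well developed for strong magnetic fields \cite{FS98,Bo10}. The corrector in Section~\ref{sec:improve} is of this classical type. The difficulty here is that the period depends on the energy, so that derivatives of $f$ grow with time.

\subsection{Outline of paper}
\textbf{Section~\ref{sec:prelim}} introduces the vector fields and the local theory, and \textbf{Section~\ref{sec:lin}} contains the linear estimates. We state the bootstrap theorem in \textbf{Section~\ref{sec:BA}} and define the dynamical variables in \textbf{Section~\ref{sec:dyn}}. The distribution function and its flow are estimated in \textbf{Section~\ref{sec:F}}, and the potential at top order in \textbf{Section~\ref{sec:top}}. We improve the bootstrap assumptions in \textbf{Section~\ref{sec:improve}}, and prove Theorem~\ref{thm:main} and Proposition~\ref{prop:sharp} in \textbf{Section~\ref{sec:end}}.

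\section{Setup and Preliminaries}\label{sec:prelim}
\subsection{Local existence}
The sets $\Kcal_\delta=\{H_0\le-\delta,\ |L|\ge\delta\}$ are compact, are preserved by the Kepler flow, and exhaust $\Ucal$. On $\Kcal_\delta$ we have $\delta^2/2\le|x|\le1/\delta$ and $|v|\ge\delta^2$.

Let $\rho$ be supported in a fixed compact subset of $\RR^3\setminus\{0\}$, and let $\BB$ be a ball centered at $0$. Then
\begin{equation}\label{ell}
\begin{gathered}
\|\Gcal\rho\|_{C^{q+1}(\BB)}\lesssim\|\rho\|_{C^q},\qquad\|\Gcal\rho\|_{H^{q+2}(\BB)}\lesssim\|\rho\|_{H^q},\\
\|\Gcal\rho\|_{H^1(\BB)}+\|\Delta^{-1}\rho\|_{H^1(\BB)}\lesssim\|\nb\Delta^{-1}\rho\|_{L^2(\RR^3)} .
\end{gathered}
\end{equation}
These are the usual potential estimates and the Sobolev inequality. For the term with $\mu$, note that $\Delta^{-1}\rho$ is harmonic near $0$.

\begin{prop}[Local existence]\label{prop:LWP}
Let $\fin\in C_c^\infty(\Ucal)$. Each of \eqref{VP} and \eqref{sec} has a unique smooth solution with compact support in $\Ucal$, on a maximal time interval. Suppose that the support stays in $\Kcal_\delta$ on a bounded interval $[0,t_1)$. Then all derivatives of the solution are bounded there in terms of $\fin,\delta,t_1$, uniformly in $\e\le1$, and the solution extends beyond $t_1$. The function $\bar f$ is invariant, and $H_0$ is constant along the characteristics of \eqref{sec}.
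\end{prop}
\begin{proof}
The classical iteration and continuation argument for the Vlasov--Poisson system \cite{Re07} applies to both systems. Indeed, the transporting field is Hamiltonian. Its $C^q(\Kcal_\delta)$ norm is at most $C(1+\|\varphi\|_{C^{q+1}})$, because $\Pi$ is bounded on $C^{q+1}(\Kcal_\delta)$. The supremum of the solution is conserved, so $\rho$ is bounded while the support is in $\Kcal_\delta$. Then $\|\varphi\|_{C^2}\lesssim\log(2+\|\nb\rho\|_{L^\infty})$, and Gronwall's inequality bounds the first derivatives of the solution. Higher derivatives satisfy linear inequalities, by \eqref{ell}. The last assertion follows from $\{H_0,\Pi\bar\varphi\}=0$.
\end{proof}

From now on we fix $\fin$, $T<T_*$, and $\delta>0$ with $\supp\bar f(s)\subset\Kcal_{4\delta}$ for $s\le T$. Since $\fin\ge0$, we have $\supp\fin\subset\supp\Pi\fin$. Set $\Kcal=\Kcal_{\delta/2}$ and $\BB=\{|x|<3/\delta\}$. Let $\chi$ be a smooth invariant function which equals $1$ on $\Kcal_\delta$ and is supported in the interior of $\Kcal$.

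\subsection{Vector fields}\label{ss:vf}
Define
\[
\Lambda=\tfrac13(v\cdot\nb_v-2x\cdot\nb_x),\qquad V=\frac{v\cdot\nb_v}{|v|^2},\qquad D=\jt\rd_t,\qquad S=D-\Lambda .
\]
A direct calculation gives
\begin{equation}\label{ids}
VH_0=1,\qquad\Lambda H_0=\tfrac23H_0,\qquad\Lambda\Omega=\Omega,\qquad[\Lambda,X_0]=X_0,\qquad[\Lambda,\Theta]=0 .
\end{equation}
The flow of $\Lambda$ identifies $\Ucal$ with $(0,\infty)_\Omega\times\Ucal_1$, where $\Ucal_1=\{z\in\Ucal:\Omega=1\}$. In these coordinates $\Lambda=\Omega\rd_\Omega$, and $\Theta$ acts on the second factor.

We call a vector field \emph{tangential} if it annihilates $H_0$. Every ellipse has minimal period $2\pi/\Omega$, so $\Ucal_1$ is a principal circle bundle. Local trivializations and an invariant partition of unity give finitely many fields on $\Ucal_1$ which commute with $\Theta$ and span the tangent spaces over a given compact set. Extending them by the flow of $\Lambda$, we obtain tangential fields
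\[
Z_1=\Theta,\ Z_2,\ \dots,\ Z_m
\]
which commute with $\Theta$, $X_0$, $\Lambda$ and $S$. Near $\Kcal$, every tangential field is a combination of the $Z_i$, with coefficients that depend on it linearly and smoothly. In particular,
\begin{equation}\label{Vdec}
V=c_0\Lambda+\sum_{i=1}^mc_iZ_i,\qquad c_0=\frac3{2H_0}.
\end{equation}

A \emph{word} is an operator $\Gamma=\Lambda^jZ^\beta S^k$, where $Z^\beta$ is any product of $|\beta|$ of the $Z_i$. We write $|\Gamma|=j+|\beta|+k$ and $\hat\Gamma=\jt^{-j}\Gamma$. For $G=G(t,z)$ and $h=h(t,x)$, set
\[
\|G\|_q(t)=\sum_{|\Gamma|\le q}\|\hat\Gamma G(t)\|_{L^\infty(\Kcal)},\qquad|h|_q(t)=\sum_{k+|\alpha|\le q}\|D^k\rd_x^\alpha h(t)\|_{L^\infty(\BB)} .
\]
The norm $|h|_{q,2}$ is defined in the same way with $L^2(\BB)$. Note that $\|h\|_q\lesssim|h|_q$.

\subsection{Velocity averages}
Write $\varrho[G]=\int G\,dv$. The next lemma shows that the growing derivative $\Lambda$ is not needed to estimate velocity averages.

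\begin{lem}\label{lem:mom}
Let $G$ be supported in $\Kcal$, and let $c(z)$ be smooth. There are smooth functions $c',c_i',c_{\beta,l}$, independent of $G$, such that
\begin{gather}
\varrho[c\Lambda G]=\varrho[c'G]+\sum_i\varrho[c_i'Z_iG],\label{mom1}\\
D^k\rd_x^\alpha\varrho[cG]=\sum_{l\le k,\ |\beta|+l\le k+|\alpha|}\varrho[c_{\beta,l}Z^\beta S^lG].\label{mom2}
\end{gather}
If $\alpha=0$, the term of \eqref{mom2} with $l=k$ is $\varrho[cS^kG]$. In particular, $|\varrho[cG]|_q\lesssim\|G\|_q$.
\end{lem}
\begin{proof}
Any vector field $W$ is the sum of $(WH_0)V$ and a tangential field. The field $V$ acts only on the velocity, so it can be integrated by parts in $\varrho$. Taking $W=\Lambda$ gives \eqref{mom1}, and taking $W=\rd_{x_i}$ gives the same formula for $\varrho[c\,\rd_{x_i}G]$. Now iterate, using $D=S+\Lambda$ and $[S,Z_i]=0$.
\end{proof}

\section{Linear Estimates}\label{sec:lin}
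\subsection{Transport estimate}
Let $\Dcal_0=\rd_t+X_0$ and $\Dcal=\Dcal_0+\e\Ccal$, where
\begin{equation}\label{Cform}
\Ccal=b_0\jt^{-1}\Lambda+\sum_{i=1}^mb_iZ_i
\end{equation}
has smooth coefficients supported in $\Kcal$. The flow of $\Dcal$ preserves $\Kcal$, because it is the Kepler flow outside $\Kcal$.

By \eqref{ids}, $\Dcal_0S=(S+1)\Dcal_0$ and $X_0\Lambda=(\Lambda-1)X_0$. For $\Gamma=\Lambda^jZ^\beta S^k$, put $\tilde\Gamma=\Lambda^jZ^\beta(S+1)^k$. Then
\begin{equation}\label{comm}
\Dcal\Gamma G=\tilde\Gamma\Dcal G+\big((\Lambda-1)^j-\Lambda^j\big)X_0Z^\beta S^kG-\e\jt^jQ_\Gamma,
\end{equation}
where $Q_\Gamma=\jt^{-j}(\tilde\Gamma\Ccal G-\Ccal\Gamma G)$. The terms of order $|\Gamma|+1$ in $G$ cancel in $Q_\Gamma$, up to the commutators $[Z_i,Z_{i'}]$, which are tangential. By the Leibniz rule, $Q_\Gamma$ is therefore a sum, with bounded coefficients, of terms
\begin{equation}\label{terms}
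(\hat\Gamma'b_i)(\hat\Gamma''G),\qquad|\Gamma'|,|\Gamma''|\le|\Gamma|,\qquad|\Gamma'|+|\Gamma''|\le|\Gamma|+1 .
\end{equation}
Each of $\Gamma',\Gamma''$ has at most $k$ factors $S$, and $\Gamma''$ has at least one factor $\Lambda$ or $Z_i$.

\begin{lem}\label{lem:transport}
Suppose that $\|b_i\|_q\lesssim1$ and that $G$ is supported in $\Kcal$. For $t\le T/\e$,
\[
\|G\|_q(t)\lesssim\|G\|_q(0)+\int_0^t\|\Dcal G\|_q\,d\tau .
\]
If $\Ccal=0$, this holds for all $t\ge0$.
\end{lem}
\begin{proof}
Let $e_j(t)$ be the supremum over $[0,t]$ of the part of $\|G\|_q$ with $j$ factors $\Lambda$. Since $X_0=\Omega Z_1$, the middle term of \eqref{comm} involves only words of length at most $|\Gamma|$, with $k$ factors $S$ and fewer than $j$ factors $\Lambda$. We integrate \eqref{comm} along the flow, and use $\int_0^t\jap\tau^i\,d\tau\le\jt^j$ for $i<j$. This gives
\[
e_j(t)\lesssim\|G\|_q(0)+\sum_{i<j}e_i(t)+\int_0^t\big(\|\Dcal G\|_q+\e\|G\|_q\big)\,d\tau .
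\]
Induction on $j$ removes the sum, and Gronwall's inequality completes the proof. If $\Ccal=0$, the term $\e\|G\|_q$ is absent.
\end{proof}

\subsection{Phase mixing estimate}
Define
\[
\Jcal G=\frac1{2\pi\Omega}\int_0^{2\pi}(\theta-\pi)\,G\circ\Theta_\theta\,d\theta .
\]
Then $\Jcal X_0=X_0\Jcal=1-\Pi$ and $\Jcal\Pi=0$. The operators $\Pi$ and $\Omega\Jcal$ commute with $\rd_t$ and with all words. Hence $\Pi$ and $\Jcal$ are bounded in every norm $\|\cdot\|_q$. We will often use
\begin{equation}\label{hom}
(1-\Pi)G=\Jcal\Dcal_0G-\rd_t\Jcal G,\qquad\rd_t\Pi G=\Pi\Dcal_0G .
\end{equation}

\begin{lem}\label{lem:mix}
If $G$ is supported in $\Kcal$ and $M\ge1$, then
\[
|\varrho[(1-\Pi)G]|_q\lesssim\|\Dcal_0G\|_{q+M-1}+\jt^{-M}\|G\|_{q+M}.
\]
\end{lem}
\begin{proof}
Since $\Jcal=\Jcal(1-\Pi)$, we can iterate \eqref{hom}:
\[
(1-\Pi)G=\sum_{i=0}^{M-1}(-\rd_t)^i\Jcal^{i+1}\Dcal_0G+(-\rd_t)^M\Jcal^MG .
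\]
Apply $\varrho$, and use $|\rd_t^ih|_q\lesssim\jt^{-i}|h|_{q+i}$ together with Lemma~\ref{lem:mom}.
\end{proof}

Set $\Flin=\fin\circ\Phi^0_{-t}$ and $\rosc=\varrho[(1-\Pi)\Flin]$. By the two lemmas, for all $q,M$ and all $t\ge0$,
\begin{equation}\label{osc}
\|\Flin\|_q\lesssim1,\qquad|\rosc|_q\lesssim\jt^{-M}.
\end{equation}

\subsection{Smoothing estimate}
\begin{lem}\label{lem:kato}
Let $g(t,z)$ be supported in $\Kcal$. For every interval $I$ and every $t_1$,
\[
\Big\|\int_I(X_0g(t))\circ\Phi^0_{t-t_1}\,dt\Big\|_{L^2}^2\lesssim\|\Theta g\|_{L^2(I;L^2)}\|\Lambda g\|_{L^2(I;L^2)},
\]
with a constant independent of $I$ and $t_1$.
\end{lem}
\begin{proof}
On $\Kcal$, the Lebesgue measure is comparable to $d\Omega\,d\sigma$, where $\sigma$ is a smooth $\Theta$-invariant measure on $\Ucal_1$. Decompose $g=\sum_kg_k$ with $\Theta g_k=ikg_k$. This decomposition is orthogonal in $L^2(\sigma)$. Let
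\[
\hat g_k(\lambda,\Omega)=\int_Ie^{i\lambda t}g_k(t,\Omega)\,dt\in L^2(\sigma).
\]
The $k$-th component of the integral in the statement is $ik\Omega e^{-ik\Omega t_1}\hat g_k(k\Omega,\Omega)$. For $k\ne0$ we substitute $\lambda=k\Omega$. Since $\hat g_k$ has compact support in $\Omega$,
\[
k^2\int\|\hat g_k(k\Omega,\Omega)\|_{L^2(\sigma)}^2d\Omega\le|k|\int\sup_\Omega\|\hat g_k(\lambda,\Omega)\|_{L^2(\sigma)}^2d\lambda\le2|k|\,\|\hat g_k\|_{L^2}\|\rd_\Omega\hat g_k\|_{L^2}.
\]
Apply Plancherel's theorem in $\lambda$, and sum over $k$ by the Cauchy--Schwarz inequality.
\end{proof}

\section{Bootstrap Assumptions and Main \emph{a priori} Estimates}\label{sec:BA}
Fix an integer $n\ge8$, and define
\begin{equation}\label{An}
A_n=1+\sup_{0<\e\le1}\Big(|\varphi|_n(0)+\sup_{t\le T/\e}\big|\Gcal\big(\bar\rho(\e t)+\rosc(t)\big)\big|_n\Big).
\end{equation}
This number is finite. Indeed, the derivatives of $f$ at $t=0$ are determined by \eqref{VP} and are polynomials in $\e$. The second term is bounded by \eqref{osc} and by $\e\jt\le1+T$.

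Consider a smooth solution on $[0,T_B]$, with $T_B\le T/\e$. The bootstrap assumptions are
\begin{equation}\label{BA}
\supp f(t)\subset\Kcal_{2\delta},\qquad|\varphi|_n(t)\le2A_n\qquad\text{for }0\le t\le T_B .
\end{equation}

\begin{thm}\label{thm:BT}
There is $\e_n>0$ such that, if $\e\le\e_n$ and \eqref{BA} holds, then on $[0,T_B]$ we have
\[
\supp f(t)\subset\Kcal_{3\delta},\qquad|\varphi|_n\le A_n .
\]
Moreover, with $F$ as in Definition~\ref{def:w},
\begin{equation}\label{expansion}
\|F\|_n\lesssim1,\qquad|\rho-\bar\rho(\e t)-\rosc|_n\lesssim\e .
\end{equation}
\end{thm}

Sections~\ref{sec:dyn}--\ref{sec:improve} prove this theorem. In them we assume \eqref{BA}, all times are in $[0,T_B]$, and $\e$ is small. Implicit constants may depend on $\fin,T,n$, but not on $\e$ or $T_B$. We set
\[
\omega(t)=\jt^{-2}+\e,
\]
and we use repeatedly that $\e\jt\lesssim1$, $\ \omega\jt\lesssim1$ and $\int_0^{T_B}\omega\,dt\lesssim1$.

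\section{Definition of Dynamical Variables}\label{sec:dyn}
\begin{defn}[The variables $(x,w)$]\label{def:w}
For $(x,w)\in\Kcal$, set
\[
\kappa(t,x,w)=\Big(1-\frac{2\e\varphi(t,x)}{|w|^2}\Big)^{1/2},\qquad v=\kappa w,\qquad F(t,x,w)=f(t,x,\kappa w).
\]
We extend $F$ by zero outside $\Kcal$.
\end{defn}

By construction, $H_0(x,w)=H_0(x,v)+\e\varphi(t,x)$ is the dynamical energy. By \eqref{BA}, $F$ is supported in $\Kcal_{3\delta/2}$, where $\chi=1$. Since $|v|\,d|v|=|w|\,d|w|$, we have
\begin{equation}\label{jac}
dv=\kappa\,dw,\qquad\rho=\varrho[\kappa F].
\end{equation}
From here on, the operators of Sections~\ref{sec:prelim} and \ref{sec:lin} act on $F$ with $w$ in place of $v$. Let $P^\perp$ be the orthogonal projection onto $w^\perp$, and write $\dot\varphi=\rd_t\varphi$.

\begin{prop}[Vlasov equation in dynamical variables]\label{prop:eq}
We have $\Dcal_0F+\e\Bcal F=0$, where $\Bcal=B+\dot\varphi V$ and
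\[
B=-\frac{2\varphi}{(1+\kappa)|w|^2}X_0-\frac1\kappa P^\perp\Big(\nb\varphi+\frac{2\varphi\,x}{|w|^2|x|^3}\Big)\cdot\nb_w .
\]
The field $B$ is tangential. If $B^0$ is the same expression with $\kappa$ replaced by $1$, then
\begin{equation}\label{B0}
\Pi B^0h=\{h,\Pi\varphi\}\qquad\text{for every invariant }h .
\end{equation}
\end{prop}
\begin{proof}
Along a characteristic of \eqref{VP},
\[
\dot x=\kappa w,\qquad P^\perp\dot w=-\frac1\kappa P^\perp\Big(\frac x{|x|^3}+\e\nb\varphi\Big),\qquad\frac d{dt}H_0(x,w)=\e\dot\varphi .
\]
These relations determine $(\dot x,\dot w)$. Both terms of $B$ annihilate $H_0$. The field $X_0+\e\Bcal$ then satisfies the three relations, because
\[
\kappa-1=-\frac{2\e\varphi}{(1+\kappa)|w|^2},\qquad\kappa-\frac1\kappa=-\frac{2\e\varphi}{\kappa|w|^2}.
\]
Next, a direct calculation gives
\[
[X_0,V]=-\frac1{|w|^2}\Big(X_0+2P^\perp\frac x{|x|^3}\cdot\nb_w\Big).
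\]
Hence $B^0=X_\varphi+[X_0,\varphi V]$, and $B^0h=\{h,\varphi\}+X_0(\varphi Vh)$ for invariant $h$. Now $\Pi X_0=0$, and $\Pi\{h,\varphi\}=\{h,\Pi\varphi\}$ since $\Theta_\theta$ is symplectic.
\end{proof}

From now on we write
\[
X=X_0+\e\chi\Bcal,\qquad\Dcal=\rd_t+X,
\]
so that $\Dcal F=0$. By \eqref{Vdec}, the field $\chi\Bcal$ has the form \eqref{Cform}. Its coefficients are smooth functions of $z$, $\e$, $\jt^{-1}$, $\varphi$, $\nb\varphi$ and $D\varphi$. Hence
\begin{equation}\label{coef}
|\varphi|_{q+1}\lesssim1\quad\text{implies}\quad\|b_i\|_q\lesssim1 .
\end{equation}
Since the derivatives of $f$ at $t=0$ are polynomials in $\e$, for every $q$ we also have
\begin{equation}\label{init}
\|F-\Flin\|_q(0)\lesssim\e .
\end{equation}

\section{Estimates on the Distribution Function and Its Flow}\label{sec:F}
\subsection{Bounds and a first decay estimate}
\begin{prop}\label{prop:low}
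If $|\varphi|_{q+1}\lesssim1$ on $[0,T_B]$, then $\|F\|_q\lesssim1$. If $q\ge1$ and $|\varphi|_{q+3}\lesssim1$ on $[0,T_B]$, then
\begin{equation}\label{lowdec}
|\rho-\varrho[\Pi F]-\rosc|_q\lesssim\e,\qquad|\dot\varphi|_{q-1}\lesssim\omega .
\end{equation}
\end{prop}
\begin{proof}
The first claim follows from Lemma~\ref{lem:transport}, \eqref{coef} and \eqref{init}.

For the second, we have $\|F\|_{q+2}\lesssim1$ and hence $\|\Bcal F\|_{q+1}\lesssim1$. The function $G=F-\Flin$ solves $\Dcal_0G=-\e\Bcal F$. By Lemma~\ref{lem:transport} and \eqref{init}, $\|G\|_{q+1}\lesssim\e\jt$. Lemma~\ref{lem:mix} with $M=1$ now gives $|\varrho[(1-\Pi)G]|_q\lesssim\e$. Together with \eqref{jac} and $\|\kappa-1\|_q\lesssim\e$, this proves the first estimate in \eqref{lowdec}.

Differentiate that estimate in $t$, and use $\rd_t\Pi F=-\e\Pi\Bcal F$ and \eqref{osc}. We get $|\rd_t\rho|_{q-1}\lesssim\omega$, and \eqref{ell} completes the proof.
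\end{proof}

In particular, the bootstrap assumptions imply
\begin{equation}\label{lowBA}
\|F\|_{n-1}\lesssim1,\qquad|\dot\varphi|_1\lesssim\omega .
\end{equation}

\subsection{Estimates on the flow}
Let $\Phi_{t,\tau}$ be the flow of $X$ from time $\tau$ to time $t$. It preserves $\Kcal$. Since $\operatorname{div}X=O(\e)$, its Jacobian determinant is bounded above and below.

\begin{lem}\label{lem:flow}
On $\Kcal$, for all $t,\tau$,
\begin{equation}\label{flow1}
(\Phi_{t,\tau})_*Z_i=O(1),\qquad(\Phi_{t,\tau})_*\Lambda=(t-\tau)X_0+O(1).
\end{equation}
If $t\le\tau$, then also
\begin{equation}\label{flow2}
(\Phi_{t,\tau})_*X_0=X_0+O(\e).
\end{equation}
\end{lem}
\begin{proof}
For a time-dependent field $W$, let $\Lcal W=\rd_tW+[X,W]$. Then
\begin{equation}\label{Lie}
(\Phi_{t,\tau})_*W(\tau)=W(t)+\int_t^\tau(\Phi_{t,t'})_*\Lcal W(t')\,dt' .
\end{equation}
We say that a field has \emph{size} $\lambda$ if it is a combination of $Z_1,\dots,Z_m$ and $\e\Lambda$ with coefficients $O(\lambda)$. The field $\chi B$ and its brackets with $Z_i$ and $\Lambda$ are tangential and bounded. By \eqref{lowBA} and $\e\le\omega$, the fields
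\[
\e\chi\Bcal,\qquad\e[\chi\Bcal,Z_i],\qquad\e[\chi\Bcal,\Lambda]
\]
therefore have size $\omega$. Also by \eqref{lowBA},
\begin{equation}\label{dtX}
\rd_tX=\sum_iO(\e\omega)Z_i+O(\e\omega\jt^{-1})\Lambda .
\end{equation}

\step{1} The fields $\Lcal Z_i=\e[\chi\Bcal,Z_i]$ and $\Lcal(\e\Lambda)=-\e X_0+\e^2[\chi\Bcal,\Lambda]$ have size $\omega$, and $\omega$ is integrable. Gronwall's inequality in \eqref{Lie} shows that the push-forwards of $Z_i$ and $\e\Lambda$ are bounded. Thus every field of size $\lambda$ has push-forward $O(\lambda)$. Since $\Lcal\Lambda$ has size $1$, \eqref{Lie} also gives
\begin{equation}\label{crude}
(\Phi_{t,\tau})_*\Lambda=O(\jap{t-\tau}).
\end{equation}

\step{2} Let $t\le t'$. Then $\jap{t-t'}\le\jap{t'}$, so \eqref{dtX} and \eqref{crude} give
\begin{equation}\label{back}
(\Phi_{t,t'})_*\rd_tX(t')=O(\e\omega(t')).
\end{equation}
Since $\Lcal X=\rd_tX$, it follows from \eqref{Lie} that $(\Phi_{t,\tau})_*X(\tau)=X(t)+O(\e)$ for $t\le\tau$. Next, $X(\tau)-X_0=\sum_iO(\e)Z_i+O(\e\omega(\tau))\Lambda$. By \eqref{crude} and $\omega(\tau)\jap\tau\lesssim1$, its push-forward to time $t$ is $O(\e)$. This proves \eqref{flow2}.

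\step{3} Take $W(t')=\Lambda+(t'-\tau)X(t')$. Then $W(\tau)=\Lambda$, and by \eqref{ids},
\[
\Lcal W=\e\chi\Bcal+\e[\chi\Bcal,\Lambda]+(t'-\tau)\rd_tX .
\]
The first two terms have size $\omega$. If $\tau\le t'\le t$, so does the third, by \eqref{dtX}. If $t\le t'\le\tau$, the push-forward of the third is $O(\omega(t'))$, by \eqref{back} and $\e\tau\lesssim1$. In both cases \eqref{Lie} gives $(\Phi_{t,\tau})_*\Lambda=W(t)+O(1)=(t-\tau)X_0+O(1)$.
\end{proof}

\begin{prop}[Smoothing estimate for the nonlinear flow]\label{prop:smooth}
Let $g(t,z)$ be supported in $\Kcal$, and let $I=[t_0,t_1]\subset[0,T_B]$. Then
\[
\Big\|\int_I(X_0g(t))\circ\Phi_{t,0}\,dt\Big\|_{L^2}\lesssim\|g\|_{L^2(I;H^1)} .
\]
\end{prop}
\begin{proof}
By the Jacobian bound, we may replace $\Phi_{t,0}$ with $\Phi_{t,t_1}$. Let $\Ncal_t=\Phi_{t,t_1}\circ\Phi^0_{t_1-t}$. By \eqref{ids}, $(\Phi^0_{t_1-t})_*\Lambda=\Lambda+(t_1-t)X_0$. Lemma~\ref{lem:flow} then gives
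\[
(\Ncal_t)_*X_0=X_0+O(\e),\qquad(\Ncal_t)_*\Lambda=O(1)+O(\e)(t_1-t)=O(1).
\]
Hence $\tilde g(t)=g(t)\circ\Ncal_t$ is supported in $\Kcal$, and $\|\Theta\tilde g\|_{L^2}+\|\Lambda\tilde g\|_{L^2}\lesssim\|g\|_{H^1}$. Moreover,
\[
(X_0g)\circ\Phi_{t,t_1}=(X_0\tilde g)\circ\Phi^0_{t-t_1}+O\big(\e|\nb g|\circ\Phi_{t,t_1}\big).
\]
Lemma~\ref{lem:kato} bounds the integral of the first term. The second term contributes at most $C\e|I|^{1/2}\|g\|_{L^2(I;H^1)}$.
\end{proof}

\section{Top Order Estimates on the Density and the Potential}\label{sec:top}
The goal of this section is the following gain of regularity.

\begin{prop}\label{prop:top}
Under the bootstrap assumptions, $|\varphi|_{2n-3}\lesssim1$.
\end{prop}

\subsection{Setting up the estimates}
Let $N=2n-2$. We single out the pure time derivatives
\[
\psi=D^N\varphi=\Gcal D^N\rho,\qquad a=\Delta^{-1}D^N\rho,
\]
and define
\begin{gather*}
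E(t)=\sum_{|\Gamma|\le N,\ \Gamma\ne S^N}\|\hat\Gamma F(t)\|_{L^2},\qquad
Y(t)=\sum_{k\le N,\ k+|\alpha|\le N+1}\|D^k\rd_x^\alpha\varphi(t)\|_{L^2(\BB)},\\
P(t)=\Big(\e\int_0^t\|\nb a(\tau)\|_{L^2(\RR^3)}^2\,d\tau\Big)^{1/2}.
\end{gather*}

\begin{lem}\label{lem:E}
We have
\begin{equation}\label{EY}
|\rho|_{N-1,2}\lesssim1+E,\qquad Y\lesssim1+E+\|\nb a\|_{L^2},\qquad E\lesssim1+P .
\end{equation}
Moreover,
\begin{equation}\label{SN}
\Dcal S^NF=-\e\,\rd_t\psi\,VF+\e Q,\qquad\|Q\|_{L^2}\lesssim1+E+Y .
\end{equation}
\end{lem}
\begin{proof}
\step{1} (Products) Consider a term \eqref{terms} with $G=F$ and $|\Gamma|\le N$. The word $\Gamma''$ has length at most $N$ and contains a factor $\Lambda$ or $Z_i$, so it is counted in $E$. If $|\Gamma'|\le n-1$, then $\hat\Gamma'b_i$ is bounded, and the term is $O(E)$ in $L^2$.

Otherwise $|\Gamma''|\le n-1$, and $\hat\Gamma''F$ is bounded by \eqref{lowBA}. By the chain rule, $\hat\Gamma'b_i$ is a sum of products of derivatives of $\varphi$, with bounded coefficients. In each product, all factors but one have order at most $N/2+1=n$, so they are bounded by \eqref{BA}. The remaining factor has order at most $N+1$, and it is counted in $Y$ unless it equals $D^{N+1}\varphi$.

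The exception occurs only for $\Gamma=S^N$. Since $\dot\varphi V=\jt^{-1}D\varphi\,V$ and $S=D-\Lambda$, the exceptional term in $Q_\Gamma$ is $\jt^{-1}D^{N+1}\varphi\,VF=\rd_t\psi\,VF$. This proves \eqref{SN}. It also proves
\begin{equation}\label{QG}
\|Q_\Gamma\|_{L^2}\lesssim1+E+Y\qquad\text{for }|\Gamma|\le N,\ \Gamma\ne S^N .
\end{equation}

\step{2} (The density) Every derivative of $\kappa$ carries a factor $\e$. Lemma~\ref{lem:mom}, \eqref{jac} and the same product argument give
\[
|\rho|_{N-1,2}\lesssim1+E+\e|\varphi|_{N-1,2}.
\]
The last term is absorbed by \eqref{ell}, which proves the first estimate in \eqref{EY}. By the two-derivative gain in \eqref{ell}, the terms of $Y$ with $k\le N-1$ are bounded by $|\rho|_{N-1,2}$. The terms with $k=N$ are bounded by $\|\psi\|_{H^1(\BB)}\lesssim\|\nb a\|_{L^2}$. This proves the second estimate.

\step{3} (The energy) We repeat the proof of Lemma~\ref{lem:transport} in $L^2$, for the words counted in $E$. The middle term of \eqref{comm} does not change the number of factors $S$, so $S^N$ never appears. By \eqref{QG} and Step 2,
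\[
E(t)\lesssim1+\e\int_0^t\big(1+E+\|\nb a\|_{L^2}\big)\,d\tau\lesssim1+P(t)+\e\int_0^tE\,d\tau .
\]
Since $P$ is nondecreasing, Gronwall's inequality gives $E\lesssim1+P$.
\end{proof}

\subsection{Decomposition of the density}
Define $G_1$ by
\[
\Dcal G_1=\e\,X_0\psi\,VF,\qquad G_1(0)=0 .
\]

\begin{lem}\label{lem:dec}
We have $\Delta a=\varrho[\kappa G_1]+r$, where $r$ is supported in $\BB$ and
\[
\|r(t)\|_{L^2}\lesssim1+P(t)+\e\|\nb a(t)\|_{L^2}.
\]
\end{lem}
\begin{proof}
Let $G_2=S^NF+\e\psi VF-G_1$. Since $V\psi=0$, \eqref{SN} gives
\[
\Dcal G_2=\e Q+\e\psi\,\Dcal(VF)+\e^2(B\psi)VF .
\]
By \eqref{lowBA}, $|VF|\lesssim\jt\lesssim\e^{-1}$. We also have $\Dcal(VF)=[X_0,V]F+\e[\Bcal,V]F=O(1)$, because $[X_0,V]$ is tangential. Therefore $\|\Dcal G_2\|_{L^2}\lesssim\e(1+E+Y)$, and \eqref{EY} gives $\|G_2\|_{L^2}\lesssim1+P$.

By Lemma~\ref{lem:mom} with $\alpha=0$ and $k=N$, and by the product argument above,
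\[
\|D^N\rho-\varrho[\kappa S^NF]\|_{L^2}\lesssim1+E+\e Y .
\]
Finally, an integration by parts in $V$ gives $|\varrho[\kappa\,\e\psi VF]|\lesssim\e|\psi|$. We add these estimates and use \eqref{EY}.
\end{proof}

\subsection{Main integral estimate}
\begin{lem}\label{lem:volt}
For $t_1\le T_B$, the integral $\Ical=\int_0^{t_1}\!\int\kappa G_1a\,dz\,dt$ satisfies
\[
\e|\Ical|\lesssim P(t_1)\Big(\e\int_0^{t_1}P^2\,dt\Big)^{1/2}.
\]
\end{lem}
\begin{proof}
Near $\supp F(\tau)$, the map $\Phi_{t,\tau}$ is the Hamiltonian flow of \eqref{VP} written in the variables $(x,w)$. By Liouville's theorem and \eqref{jac}, it carries $\kappa(\tau)\,dz$ to $\kappa(t)\,dz$ there. Duhamel's formula gives
\[
\Ical=\e\int_0^{t_1}\!\!\int_0^t\!\int(\kappa\,X_0\psi\,VF)(\tau)\;\big(a(t)\circ\Phi_{t,\tau}\big)\,dz\,d\tau\,dt .
\]
We integrate by parts in $V$. Since $X_0\psi=w\cdot\nb\psi$ and $V$ acts only on $w$, we have $\operatorname{div}(\kappa X_0\psi\,V)=O(|\nb\psi|)$. By \eqref{Vdec} and \eqref{flow1},
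\[
V\big(a(t)\circ\Phi_{t,\tau}\big)=c_0\,(t-\tau)\,(X_0a(t))\circ\Phi_{t,\tau}+O\big(|\nb a(t)|\circ\Phi_{t,\tau}\big).
\]
Thus $\Ical=\Ical_1+\Ical_2$, where
\[
\Ical_1=-\e\int_0^{t_1}\!\!\int_0^t(t-\tau)\int(\kappa Fc_0X_0\psi)(\tau)\;\big((X_0a(t))\circ\Phi_{t,\tau}\big)\,dz\,d\tau\,dt .
\]
The term $\Ical_2$ has no growing factor. By \eqref{ell} and the Cauchy--Schwarz inequality,
\[
\e|\Ical_2|\lesssim\e^2\int_0^{t_1}\|\nb a(t)\|_{L^2}\int_0^t\|\nb a(\tau)\|_{L^2}\,d\tau\,dt\lesssim\e\int_0^{t_1}\|\nb a(t)\|_{L^2}P(t)\,dt .
\]
One more application of the Cauchy--Schwarz inequality gives the claimed bound for $\Ical_2$.

In $\Ical_1$ we substitute $z=\Phi_{\tau,0}(y)$. This turns $(\kappa F)(\tau)\,dz$ into $(\kappa F)(0)\,dy$, which does not depend on time. Set
\[
u_1(\tau)=\big(X_0(\chi c_0\psi(\tau))\big)\circ\Phi_{\tau,0},\qquad u_2(t)=\big(X_0(\chi a(t))\big)\circ\Phi_{t,0}.
\]
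The functions $\chi$ and $c_0$ are invariant, and $\chi=1$ on the support of $F$. Writing $t-\tau=\int_\tau^tdt'$, we obtain
\[
\Ical_1=-\e\int_0^{t_1}\!\int(\kappa F)(0,y)\Big(\int_0^{t'}u_1\,d\tau\Big)\Big(\int_{t'}^{t_1}u_2\,dt\Big)\,dy\,dt' .
\]
By Proposition~\ref{prop:smooth} and \eqref{ell}, the two inner integrals are bounded in $L^2_y$ by $C\e^{-1/2}P(t')$ and $C\e^{-1/2}P(t_1)$, respectively. Hence
\[
\e|\Ical_1|\lesssim P(t_1)\,\e\int_0^{t_1}P(t')\,dt'\lesssim P(t_1)\Big(\e\int_0^{t_1}P^2\,dt\Big)^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:top}]
We multiply the equation of Lemma~\ref{lem:dec} by $-\e a$ and integrate over $[0,t_1]\times\RR^3$. By Lemmas~\ref{lem:dec} and \ref{lem:volt},
\[
P(t_1)^2\le\e|\Ical|+\e\int_0^{t_1}\|a\|_{L^2(\BB)}\|r\|_{L^2}\,dt\lesssim P(t_1)\Big(1+\Big(\e\int_0^{t_1}P^2\,dt\Big)^{1/2}+\e P(t_1)\Big).
\]
The last term is absorbed, and we get $P(t_1)^2\lesssim1+\e\int_0^{t_1}P^2\,dt$. Since $\e t_1\le T$, Gronwall's inequality gives $P\lesssim1$. Then $|\rho|_{N-1,2}\lesssim1$ by \eqref{EY}. Finally, \eqref{ell} and the embedding $H^2(\BB)\subset L^\infty(\BB)$ give $|\varphi|_{N-1}\lesssim1$.
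\end{proof}

\section{Improving the Bootstrap Assumptions}\label{sec:improve}
Since $n\ge8$, we have $2n-3\ge n+5$. Propositions~\ref{prop:top} and \ref{prop:low} give
\begin{equation}\label{high}
|\varphi|_{n+5}+\|F\|_{n+4}\lesssim1,\qquad|\dot\varphi|_{n+1}\lesssim\omega,
\end{equation}
and \eqref{lowdec} holds with $q=n$. In this section $\bar f,\bar\rho,\bar\varphi$ are evaluated at $s=\e t$, and $O_n(\lambda)$ denotes a function with $\|\cdot\|_n\lesssim\lambda$.

\subsection{Improving the bound on the potential}
Let $h=\Pi F$. By \eqref{hom},
\[
\rd_th=-\e\Pi\Bcal h-\e\Pi\Bcal(1-\Pi)F .
\]
We have $\Lambda h=Dh-Sh=-\e\jt\Pi\Bcal F-Sh=O_n(1)$, and hence $Vh=O_n(1)$. Also $(B-B^0)h=O_n(\e)$. By \eqref{B0} and \eqref{high},
\[
\Pi\Bcal h=\{h,\Pi\varphi\}+O_n(\omega).
\]
For the other term, \eqref{hom} gives $(1-\Pi)F=-\rd_t\Jcal F-\e\Jcal\Bcal F$. Therefore
\[
\Pi\Bcal(1-\Pi)F=-\rd_t\Pi\Bcal\Jcal F+\Pi(\rd_t\Bcal)\Jcal F-\e\Pi\Bcal\Jcal\Bcal F=-\rd_t\Pi\Bcal\Jcal F+O_n(\omega).
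\]
Here we used $\rd_t\Bcal=\rd_tB+D\dot\varphi\,\jt^{-1}V$ and \eqref{high}.

Now set
\[
u=h-\e\Pi\Bcal\Jcal F-\bar f .
\]
This function is invariant and supported in $\Kcal_{3\delta/2}$. The field $X_{\Pi\varphi}$ is tangential, and its coefficients are $O_n(1)$. Subtracting \eqref{sec}, we obtain
\[
(\Dcal_0+\e\chi X_{\Pi\varphi})u=-\e\{\bar f,\Pi(\varphi-\bar\varphi)\}+O_n(\e\omega).
\]
Since $\{\bar f,\Pi(\varphi-\bar\varphi)\}=-\Pi\big(\nb_w\bar f\cdot\nb_x(\varphi-\bar\varphi)\big)$, the estimates \eqref{ell}, \eqref{lowdec} and \eqref{osc} give
\[
\|\{\bar f,\Pi(\varphi-\bar\varphi)\}\|_n\lesssim|\rho-\bar\rho|_n\lesssim\|u\|_n+\omega .
\]
Moreover, $\|u\|_n(0)\lesssim\e$ by \eqref{init}, because $\Pi\Flin=\Pi\fin$ and each time derivative of $\bar f(\e t)$ produces a factor $\e$. Lemma~\ref{lem:transport} and Gronwall's inequality now give $\|u\|_n\lesssim\e$.

Together with \eqref{lowdec}, this proves \eqref{expansion}. By \eqref{ell} and \eqref{An},
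\[
|\varphi|_n\le A_n-1+C\e\le A_n
\]
for small $\e$.

\subsection{Improving the support condition}
Here we work in the variables $(x,v)$. Choose a smooth invariant function $\zeta(0,\cdot)$ which equals $1$ on $\supp\Pi\fin$, and extend it by
\[
\rd_s\zeta+\{\zeta,\Pi\bar\varphi\}=0 .
\]
Then $\zeta(s,\cdot)$ is invariant. If its initial support is close enough to $\supp\Pi\fin$, then $\supp\zeta(s,\cdot)\subset\Kcal_{3\delta}$ for $s\le T$. This choice does not depend on $\e$.

Let $z(t)$ be a characteristic of \eqref{VP} which starts in $\supp\fin$, and let $\eta=\Jcal\{\zeta,\bar\varphi\}$. Along $z(t)$,
\[
\frac d{dt}\zeta=\e\{\zeta,\varphi-\bar\varphi\}+\e(1-\Pi)\{\zeta,\bar\varphi\},\qquad\frac d{dt}\eta=(1-\Pi)\{\zeta,\bar\varphi\}+O(\e).
\]
By \eqref{expansion} and \eqref{osc}, $|\nb(\varphi-\bar\varphi)|\lesssim\omega$. Hence $\frac d{dt}(\zeta-\e\eta)=O(\e\omega)$, and $\zeta(\e t,z(t))=1+O(\e)$. In particular $z(t)\in\Kcal_{3\delta}$. This completes the proof of Theorem~\ref{thm:BT}.\qed

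\section{Continuity Argument: Proof of the Main Theorem}\label{sec:end}
\subsection{Existence and bounds}
Let $n\ge8$ and $\e\le\e_n$. By \eqref{An} and Proposition~\ref{prop:LWP}, \eqref{BA} holds for small $T_B>0$. The set of $T_B\le T/\e$ for which the solution exists and satisfies \eqref{BA} is closed by Proposition~\ref{prop:LWP}. It is open by the same proposition and Theorem~\ref{thm:BT}. Hence \eqref{BA} and the conclusions of Theorem~\ref{thm:BT} hold on $[0,T/\e]$.

Take $\e_0=\e_8$. If $\e_n\le\e\le\e_0$, the time interval has length at most $T/\e_n$, and Proposition~\ref{prop:LWP} bounds all derivatives. Thus, for all $\e\le\e_0$ and all $q$,
\begin{equation}\label{all}
|\varphi|_q+\|F\|_q\le C_q\qquad\text{on }[0,T/\e].
\end{equation}
This is part (2) of Theorem~\ref{thm:main}. Part (1) follows, since $\Lambda$ and the $Z_i$ span all directions, and the change of variables has bounded derivatives by \eqref{all}.

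\subsection{Decay to all orders}
For a positive weight $\lambda=\lambda(t,\e)$, we write $G\in\Ocal(\lambda)$ if
\[
G=\sum_{j=0}^J\Lambda^jG_j,\qquad\supp G_j\subset\Kcal,\qquad|Z^\beta S^kG_j|\le C_{\beta,k}\lambda\quad\text{for all }\beta,k,
\]
with $J$ and the constants independent of $\e$. By \eqref{all}, $F\in\Ocal(1)$. We need three properties of these classes.
\begin{enumerate}
\item[(a)] If $|D^k\rd_z^\alpha b|\lesssim\lambda'$ on $\Kcal$ for all $k,\alpha$, then multiplication by $b$ maps $\Ocal(\lambda)$ to $\Ocal(\lambda\lambda')$. This follows by commuting $b$ with the powers of $\Lambda$.
\item[(b)] The class $\Ocal(\lambda)$ is preserved by $\Lambda,Z_i,S,\Pi$ and $\Jcal$. Both $\rd_t=\jt^{-1}(S+\Lambda)$ and multiplication by $\e$ map it to $\Ocal(\lambda\jt^{-1})$.
\item[(c)] If $G\in\Ocal(\lambda)$, then $|\varrho[G]|_q\lesssim\lambda$ for all $q$. This follows from \eqref{mom1} and \eqref{mom2}.
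\end{enumerate}

Set $\lambda_{p,k}=\jt^{-p}+\e^k$. We prove by induction on $p$ that
\begin{equation}\label{ind}
\rd_t^kF\in\Ocal(\lambda_{p,k}),\qquad|\rd_t^k\varphi|_q\lesssim\lambda_{p,k}\qquad\text{for all }k,q\ge0 .
\end{equation}
This is true for $p=0$ by \eqref{all}, and it is always true for $k=0$. Assume it for some $p$. Since $\lambda_{p,k}\lambda_{p,k'}\lesssim\lambda_{p,k+k'}$, the Leibniz and chain rules give $\rd_t^k(\Bcal F)\in\Ocal(\lambda_{p,k})$ for all $k\ge0$. For $k\ge1$, the identities \eqref{hom} give
\[
\rd_t^kF=-\Jcal\rd_t(\rd_t^kF)-\e\Jcal\rd_t^k(\Bcal F)-\e\Pi\rd_t^{k-1}(\Bcal F).
\]
By (b), the first two terms are in $\Ocal(\lambda_{p,k}\jt^{-1})$. The third is in $\Ocal(\e\lambda_{p,k-1})$. Both weights are at most $C\lambda_{p+1,k}$, so $\rd_t^kF\in\Ocal(\lambda_{p+1,k})$.

In addition, $\rd_t^k((\kappa-1)F)\in\Ocal(\e\lambda_{p,k})$. By \eqref{jac}, (c) and \eqref{ell}, we get $|\rd_t^k\varphi|_q\lesssim\lambda_{p+1,k}$. This proves \eqref{ind}.

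Since $\int cf\,dv=\varrho[c(x,\kappa w)\kappa F]$, part (3) follows from \eqref{ind}, (a), (c) and \eqref{ell}.

\subsection{Spherical symmetry}
Let $\fin$ be spherically symmetric. By uniqueness, so are $f$, $F$ and $\bar f$. Then $\{|L|,\Pi\bar\varphi\}=0$, and $T_*=\infty$.

Write $F=F_++F_-$, with $F_+$ even and $F_-$ odd in $w$. The reflection $w\mapsto-w$ preserves the classes $\Ocal(\lambda)$, because it commutes with $\Lambda$ and $S$ and preserves tangential fields. It reverses $X_0$ and $B$, and it preserves $V$. The even part of the Vlasov equation is therefore
\begin{equation}\label{even}
\rd_tF_++X_0F_-=-\e\big(BF_-+\dot\varphi VF_+\big).
\end{equation}
The function $F_-$ depends only on $|x|$, $|w|$ and $x\cdot w$, and it is odd in $x\cdot w$. Each Kepler ellipse is symmetric about its major axis, so $\Pi F_-=0$.

We prove by induction on $p$ that
\[
\rd_tF,\ F_-\in\Ocal(\jt^{-p}),\qquad|\dot\varphi|_q\lesssim\jt^{-p}\quad\text{for all }q .
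\]
The case $p=0$ follows from \eqref{all}. Assume the claim for some $p$. Then $\rd_t(\Bcal F)\in\Ocal(\jt^{-p})$, and the right side of \eqref{even} is in $\Ocal(\jt^{-p-1})$. Hence both
\[
(1-\Pi)\rd_tF=-\Jcal\rd_t^2F-\e\Jcal\rd_t(\Bcal F)\qquad\text{and}\qquad\Pi\rd_tF=\Pi(\rd_tF_++X_0F_-)
\]
are in $\Ocal(\jt^{-p-1})$. By \eqref{even}, so is $F_-=\Jcal X_0F_-$. The bound for $\dot\varphi$ follows from \eqref{jac}, (c) and \eqref{ell}, as before. This closes the induction. Part (4) follows, and the proof of Theorem~\ref{thm:main} is complete.\qed

\subsection{Proof of Proposition~\ref{prop:sharp}}
We place a light ring on an inclined orbit inside a distant ring, whose torque rotates its plane. For invariant data the term with $\mu$ vanishes, because $\Pi(x/|x|^3)=-\Pi X_0v=0$.

Let $g_2\ge0$ be smooth, invariant, and concentrated near a circular orbit of large radius in the plane $x_3=0$. Let $\varphi_2=\Gcal\varrho[g_2]$. By the multipole expansion of a ring, on $\{|x|\le2\}$ we have
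\[
\varphi_2=\text{const}+b\,(3x_3^2-|x|^2+\text{error}),\qquad b\ne0,
\]
where the error can be made arbitrarily small in $C^1$.

Let $z_0$ lie on a circular orbit of radius $1$ whose angular momentum is a unit vector $\nu$ with $0<|\nu_3|<1$. On this orbit $\Pi(x_3x)=\frac12(e_3-\nu_3\nu)$. Hence, for $W=X_{\Pi\varphi_2}$, the vector
\[
WL(z_0)=-\Pi(x\times\nb\varphi_2)(z_0)
\]
is close to $3b\nu_3\,\nu\times e_3$. Its component $\xi$ orthogonal to $\nu$ is therefore nonzero.

Choose $a\in C_c^\infty(\{|x|<2\})$ equal to $-(\nu\cdot x)(\xi\cdot x)$ for $|x|\le3/2$. Applying $W$ to the identity $x\cdot L=0$, we get $W(\nu\cdot x)=-\xi\cdot x$ on the orbit of $z_0$. Since $\nu\cdot x=0$ there,
\[
\{\Pi a,\Pi\varphi_2\}(z_0)=\Pi\big((\xi\cdot x)^2\big)(z_0)=\tfrac12|\xi|^2>0 .
\]
Let $g_1\ge0$ be a nonzero smooth invariant function supported near this orbit, where the bracket is positive. Take $\fin=\sigma g_1+g_2$ with $\sigma>0$. As $\Pi a$ vanishes near $\supp g_2$,
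\[
\frac d{ds}\int a\bar\rho\,dx\,\Big|_{s=0}=\sigma\int g_1\{\Pi a,\Pi\varphi_2\}\,dz+O(\sigma^2),
\]
which is positive for small $\sigma$. Fix such a $\sigma$. Then there is $\gamma\in(0,T_*)$ such that $\frac d{ds}\int a\bar\rho\,dx\ge2\gamma$ on $[0,\gamma]$. By \eqref{expansion} and \eqref{osc}, for $t\le\gamma/\e$,
\[
\frac d{dt}\int a\rho\,dx\ge2\gamma\e-C\e\jt^{-1}-C\jt^{-3}.
\]
If $t\ge\e^{-1/2}$ and $\e$ is small, the right side is at least $\gamma\e$.\qed

\begin{thebibliography}{99}
\bibitem{Bed21} J.~Bedrossian, \emph{Nonlinear echoes and Landau damping with insufficient regularity}, Tunis. J. Math. 3 (2021).
\bibitem{BMM16} J.~Bedrossian, N.~Masmoudi and C.~Mouhot, \emph{Landau damping: paraproducts and Gevrey regularity}, Ann. PDE 2 (2016).
\bibitem{Bo10} M.~Bostan, \emph{Transport equations with disparate advection fields. Application to the gyrokinetic models in plasma physics}, J. Differential Equations 249 (2010).
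\bibitem{CL24} S.~Chaturvedi and J.~Luk, \emph{Linear and nonlinear phase mixing for the gravitational Vlasov--Poisson system under an external Kepler potential}, arXiv:2409.14626.
\bibitem{Eo26} S.~Eo, \emph{Nonlinear phase mixing in Einstein--Vlasov system near Schwarzschild spacetime}, arXiv:2609.13394.
\bibitem{FRS26} E.~Faou, F.~Rousset and T.~Seetohul, \emph{Large time nonlinear dynamics close to inhomogeneous stationary states of the Vlasov-HMF model}, arXiv:2609.16998.
\bibitem{FS98} E.~Fr\'enod and E.~Sonnendr\"ucker, \emph{Homogenization of the Vlasov equation and of the Vlasov--Poisson system with a strong external magnetic field}, Asymptot. Anal. 18 (1998).
\bibitem{HS25} M.~Had\v zi\'c and M.~Schrecker, \emph{On quantitative linear gravitational relaxation}, arXiv:2505.14856.
\bibitem{Ka66} T.~Kato, \emph{Wave operators and similarity for some non-selfadjoint operators}, Math. Ann. 162 (1966).
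\bibitem{KW25} B.~Kepka and K.~Widmayer, \emph{Modified scattering dynamics in the Vlasov--Poisson equation near an attractive point mass}, arXiv:2511.04363.
\bibitem{MV11} C.~Mouhot and C.~Villani, \emph{On Landau damping}, Acta Math. 207 (2011).
\bibitem{PWY22} B.~Pausader, K.~Widmayer and J.~Yang, \emph{Stability of a point charge for the repulsive Vlasov--Poisson system}, arXiv:2207.05644.
\bibitem{Re07} G.~Rein, \emph{Collisionless kinetic equations from astrophysics: the Vlasov--Poisson system}, Handbook of Differential Equations: Evolutionary Equations, Vol.~III, Elsevier, 2007.
\bibitem{RS20} P.~Rioseco and O.~Sarbach, \emph{Phase space mixing in an external gravitational central potential}, Class. Quantum Grav. 37 (2020).
\bibitem{Smu16} J.~Smulevici, \emph{Small data solutions of the Vlasov--Poisson system and the vector field method}, Ann. PDE 2 (2016).
\bibitem{ST16} S.~Sridhar and J.~R.~Touma, \emph{Stellar dynamics around a massive black hole I: secular collisionless theory}, Mon. Not. R. Astron. Soc. 458 (2016); arXiv:1509.02397.
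\end{thebibliography}

\end{document}
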